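# Testing Isomorphism of Map Graphs in Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** A map graph records which nations of a map touch, a single common point being enough. We give a polynomial-time isomorphism test for map graphs, on the sphere and on every other fixed surface. The input consists of the two abstract graphs. No map is required, and neither the treewidth nor the number of nations at a point is restricted. The result is a special case of a dichotomy. Fix a minor-closed class $\mathcal C$ and an integer $r$, and consider the induced subgraphs of $r$-th powers of graphs in $\mathcal C$. If $\mathcal C$ excludes an apex graph, isomorphism of these graphs can be decided in polynomial time. If it does not and $r\ge 4$, the problem is as hard as isomorphism of arbitrary graphs.

## 1 Introduction

Chen, Grigni, and Papadimitriou [4] introduced map graphs as a relaxation of planarity. A *map* is a finite collection of closed disks on the sphere, called *nations*, with disjoint interiors. Its *map graph* has one vertex per nation, and two vertices are adjacent when their nations have a common point. It is a *$k$-map graph* if no point belongs to more than $k$ nations. A graph $G=(V,E)$ is a map graph exactly when it has a *witness*: a planar bipartite graph $W$, with $V$ as one of its two vertex classes, such that $G=W^2[V]$ [4]. Maps on other surfaces correspond in the same way to witnesses on those surfaces [6].

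The basic algorithmic question about this class is how much of the theory of planar graphs survives when only $G$ is given and the map is hidden. Much of the work concerns recognition. Thorup [23] announced a polynomial-time algorithm. Cubic algorithms are known for 4-map graphs [3, 5], and a linear one for graphs with an outerplanar witness [18]. Angelini, Bekos, Da Lozzo, Gronemann, Montecchiani, and Tappini [1] gave a linear-time algorithm for inputs of bounded treewidth. They asked for efficient algorithms beyond this restriction and for extensions to other surfaces.

We study the companion problem of *isomorphism*, which takes linear time for planar graphs [14]. Finding witnesses does not solve it, because they are far from unique. For instance, a star and a subdivided $K_4$ are both witnesses of $K_4$.

The known polynomial-time tests do not apply either. They cover bounded degree [16], excluded minors [22], excluded topological minors [10], and bounded rank-width [13]. Map graphs have unbounded degree and rank-width, and already 4-map graphs contain a subdivision of every graph. To see the latter, draw the graph, subdivide it until each edge has at most one crossing, and complete each crossing to a $K_4$. The best bound we are aware of for map graphs is Babai's quasipolynomial bound for all graphs [2].

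**Our contribution.** We show that the problem is polynomial.

**Theorem 1.** *For every fixed surface, there is a polynomial-time algorithm that, given two map graphs on that surface, decides whether they are isomorphic and, if so, returns an isomorphism. No map or witness is part of the input.*

The proof works for a much larger family of graphs. The *$r$-th power* $H^r$ of a graph $H$ joins every two vertices at distance at most $r$. For a class $\mathcal C$, let $\mathcal C^{(r)}$ consist of the induced subgraphs of $r$-th powers of members of $\mathcal C$. An *apex graph* is a graph that can be made planar by deleting one vertex.

**Theorem 2.** *Let $\mathcal C$ be a minor-closed class and let $r\ge1$.*

*(a) If some apex graph is not in $\mathcal C$, then isomorphism of vertex-colored graphs in $\mathcal C^{(r)}$ can be decided, and an isomorphism found, in polynomial time.*

*(b) If all apex graphs are in $\mathcal C$ and $r\ge4$, then graph isomorphism reduces in polynomial time to isomorphism in $\mathcal C^{(r)}$.*

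Part (a) covers, for example, all fixed powers of graphs of bounded genus. Part (b) contrasts with the case $r=1$, where every proper minor-closed class is tractable [22].

The degree of the polynomial in part (a) depends on $\mathcal C$ and $r$, and it is very large. The witness appears only in the analysis, so our algorithm does not recognize map graphs.

**Proof strategy.** The general scheme comes from Ponomarenko [22], Neuen [20], and Grohe, Neuen, and Wiebking [12]. One fixes a vertex and alternates color refinement with the splitting of small color classes. This confines the symmetries to a group that the methods of Luks [16] and Miller [17] can handle. One then shows that each remaining component has a small boundary, since otherwise many disjoint trees would form a forbidden minor. We also remove homogeneous edge sets before taking components, as Grohe and Neuen do for rank-width [11].

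Two steps of this scheme fail for map graphs.

First, a point shared by many nations can act like a vertex in a small color class, although it is not a vertex of $G$. We therefore use a different splitting rule. It splits a color class whenever some vertex is adjacent to a constant fraction of it, but not to all of it. The rule rests on the semi-ladder bound of Fabiański, Pilipczuk, Siebertz, and Toruńczyk [9].

Second, disjoint trees of $G$ may cross in the witness. Such a crossing can even be invisible, because the edges it creates may already be present in $G$. We build the trees directly in the witness, and we show that invisible crossings are confined to a region of bounded radius. In that region, the excluded apex graph bounds the treewidth. Invisible crossings are also the source of the hardness in Theorem 2(b).

**Paper structure.** Section 2 collects the tools we cite. Section 3 proves basic properties of $\mathcal C^{(r)}$. Section 4 contains the main structural theorem, and Section 5 the algorithm. Section 6 lists open problems. Theorem 2(b) is proved in the appendix.

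## 2 Preliminaries

Graphs are finite and simple. In a graph $G=(V,E)$ we write $u\sim v$ if $u=v$ or $uv\in E$, and we put $N[v]=\{u:u\sim v\}$. For $A\subseteq V$, let $A^\perp=\bigcap_{a\in A}N[a]$, with $\emptyset^\perp=V$. Sets of the form $A^\perp$ are *closed*.

Until the end of Section 5 we fix $r$ and a minor-closed class $\mathcal C$ that excludes an apex graph. We also fix $h\ge2$ with $K_{h,h}\notin\mathcal C$. A *constant* depends only on $\mathcal C$ and $r$.

**Witnesses.** Let $G=H^r[V]$ with $H\in\mathcal C$. We call $H$ a *witness* of $G$, and $d$ always denotes distance in $H$. Thus $u\sim v$ if and only if $d(u,v)\le r$. The *profile* of a vertex $a$ on $Y\subseteq V(H)$ is the vector $(\min\{d(a,y),r+1\})_{y\in Y}$. There are at most $(r+2)^{|Y|}$ profiles on $Y$.

**Property 1** (Eppstein [7]). *There is a nondecreasing function $f$ such that every connected graph in $\mathcal C$ of diameter $D$ has treewidth at most $f(D)$.*

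**Property 2** (uniform quasi-wideness; see [19]). *There is a constant $\sigma$ such that for every $m$ there is an $m'$ with the following property. If $H\in\mathcal C$ and $A$ is a set of $m'$ vertices of $H$, then for some $Y\subseteq V(H)$ with $|Y|\le\sigma$, there are $m$ vertices of $A\setminus Y$ at pairwise distance more than $2r$ in $H-Y$.*

**Disjoint paths and set systems.** We use the following form of Menger's theorem.

**Property 3** (Perfect [21]). *Let $F$ be a graph and $B\subseteq V(F)$. The sets $I$ for which there are $|I|$ disjoint paths from $I$ to $B$ are the independent sets of a matroid. The rank of a set $U$ is the minimum size of a vertex set that meets every path from $U$ to $B$.*

By the sunflower lemma [8], among sufficiently many sets of bounded size there are any prescribed number whose pairwise intersections all equal one set, the *kernel*. We also use that a digraph with $m$ vertices and maximum out-degree $D$ has an independent set of size at least $m/(2D+1)$.

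**Permutation groups.** A group is *$t$-bounded* if each of its composition factors is isomorphic to a subgroup of the symmetric group $S_t$. This property passes to subgroups, quotients, and extensions [16]. A *$t$-bounded coset* of bijections $\Omega\to\Omega'$ is a set $\lambda\circ\Gamma$, where $\Gamma\le\mathrm{Sym}(\Omega)$ is $t$-bounded. It is represented by $\lambda$ and generators of $\Gamma$.

**Property 4** (Miller [17]; see also [20]). *Fix $t$. Suppose we are given a $t$-bounded coset $\Lambda$ of bijections $\Omega\to\Omega'$, and families $\mathcal E$ and $\mathcal E'$ of subsets of $\Omega$ and $\Omega'$. The elements of $\Lambda$ that map $\mathcal E$ onto $\mathcal E'$ form an empty set or a $t$-bounded coset, which can be computed in polynomial time.*

By applying Property 4 once per label, we can also restrict $\Lambda$ to the bijections that preserve a labeling of the tuples of bounded length.

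## 3 Basic Properties of Powers and Their Witnesses

Let $G=H^r[V]$ with $H\in\mathcal C$, and let $n=|V|$. A *semi-ladder of length $k$* consists of vertices $a_1,\dots,a_k,b_1,\dots,b_k$ of $G$ such that $a_i\not\sim b_i$ for all $i$, and $a_i\sim b_j$ whenever $j<i$. The next lemma is from [9]. We include its short proof.

**Lemma 1.** *There is a constant $\ell$ such that $G$ has no semi-ladder of length $\ell$.*

*Proof.* The vertices $a_i$ of a semi-ladder are distinct. If there are sufficiently many, Property 2 gives a set $Y$ and three vertices $a_i,a_j,a_k$, with $i<j<k$, that have the same profile on $Y$ and pairwise distance more than $2r$ in $H-Y$. There are paths of length at most $r$ from $b_i$ to $a_j$ and to $a_k$, and one of them must meet $Y$. As the profiles agree, $d(a_i,b_i)\le r$, a contradiction. ∎

A *trace* on $A\subseteq V$ is the intersection of $A$ with a closed set. Intersections of traces are traces, and $A$ itself is a trace.

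**Lemma 2.** *Every chain $U_0\supsetneq U_1\supsetneq\dots\supsetneq U_k$ of traces on $A$ has $k<\ell$. Every closed set equals $B^\perp$ for some $B$ with $|B|<\ell$. In particular, there are at most $(n+1)^\ell$ closed sets.*

*Proof.* For $i\ge1$ choose $a_i\in U_{i-1}\setminus U_i$. As $U_i$ is a trace, some vertex $b_i$ satisfies $U_i\subseteq N[b_i]$ and $a_i\not\sim b_i$. These vertices form a semi-ladder, so $k<\ell$.

For the second statement, build a closed set by intersecting neighborhoods one at a time, and skip those that change nothing. The first statement, with $A=V$, bounds the number of steps. ∎

We can now give the splitting rule.

**Lemma 3.** *For every $\varepsilon\in(0,1)$ there is an integer $t=t(\varepsilon,\ell)$ with the following property. Suppose that $\varepsilon|A|<|N[w]\cap A|<|A|$ for some vertex $w$. Then we can compute in polynomial time a partition of $A$ into at least $2$ and at most $t$ sets that depends on $(G,A)$ in an isomorphism-invariant way.*

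*Proof.* The *depth* of a trace $U$ on $A$ is the largest number of steps in a strictly decreasing chain of traces from $A$ to $U$. By Lemma 2, depths are less than $\ell$, and we can list all traces and their depths in polynomial time.

Put $\varepsilon_1=\varepsilon$ and $\varepsilon_{j+1}=\varepsilon_j^2/4$. Let $\mathcal U_j$ be the family of traces of depth at least $j$ and size at least $\varepsilon_j|A|$. By assumption $\mathcal U_1\neq\emptyset$. Choose the largest $j$ with $\mathcal U_j\ne\emptyset$.

The intersection of two different members of $\mathcal U_j$ has depth at least $j+1$, so it has fewer than $\varepsilon_{j+1}|A|$ elements. Suppose that $\mathcal U_j$ has $m=\lceil 2/\varepsilon_j\rceil$ different members, and put $x=m\varepsilon_j\in[2,3]$. Their union has at least $(x-x^2/8)|A|>|A|$ elements, which is impossible. Hence $|\mathcal U_j|\le 2/\varepsilon_\ell$.

Partition $A$ according to membership in the sets of $\mathcal U_j$. These sets are nonempty proper subsets of $A$, so we obtain at least $2$ and at most $2^{2/\varepsilon_\ell}$ sets. ∎

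From now on, let
$$c=(r+2)^{h-1},\qquad q=c+1 .$$
The following lemma will supply the contradiction in Section 4.

**Lemma 4.** *There is a constant $M_0$ such that the following holds for every $S\subseteq V$ with $|S|\le q^2$. The graph $H$ does not contain $M_0$ pairwise disjoint connected subgraphs, each of which contains $q$ vertices $a\in V$ with pairwise different sets $N[a]\cap S$.*

*Proof.* Suppose that $W_1,\dots,W_{M_0}$ are such subgraphs, and mark the $q$ vertices in each. For every marked vertex $a$ of $W_j$ and every $w\in N[a]\cap S$, choose a shortest path from $a$ to $w$ in $H$. Let $L_j$ consist of $S$ and the vertices of these paths. Then $|L_j|\le b$, where $b=q^2+q^3(r+1)$.

If $M_0$ is large enough, then $b+(2b+1)h2^b$ of the sets $L_j$ form a sunflower. Its kernel $Y$ contains $S$. Discard the at most $b$ indices for which $W_j$ meets $Y$. Each set $L_j\setminus Y$ meets at most $b$ of the subgraphs. Hence we can keep $h2^b$ indices for which the sets $V(W_j)\cup(L_j\setminus Y)$ are pairwise disjoint.

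For these indices, let $W_j'$ be the component of $H[V(W_j)\cup(L_j\setminus Y)]$ that contains $W_j$. Let $Y_j$ be the set of vertices of $Y$ with a neighbor in $W_j'$. Some $h$ indices have the same set $Y_j$. This set has fewer than $h$ elements, as otherwise contracting the $h$ subgraphs gives a $K_{h,h}$ minor.

Fix one of these indices $j$ and a marked vertex $a$ of $W_j$. On each chosen path from $a$ to $S$, the first vertex of $Y$ belongs to $Y_j$. So, for $w\in S$, we have $a\sim w$ if and only if $d(a,y)+d(y,w)\le r$ for some $y\in Y_j$. Thus $N[a]\cap S$ is determined by the profile of $a$ on $Y_j$. There are at most $c<q$ profiles, a contradiction. ∎

## 4 Sparse Partitions

Let $G$ and $H$ be as in Section 3. A partition of $V$ is *equitable* if, for all parts $A$ and $B$, the number $|N[u]\cap B|$ is the same for all $u\in A$.

**Definition 1.** A partition of $V$ is *$\varepsilon$-sparse* if it is equitable and, for every part $A$ and every vertex $w$, either $A\subseteq N[w]$ or $|N[w]\cap A|\le\varepsilon|A|$.

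Fix an $\varepsilon$-sparse partition. Two parts $A$ and $B$, possibly equal, form a *full* pair if $u\sim v$ for all $u\in A$ and $v\in B$. They form a *thin* pair if this holds for some but not all choices of $u$ and $v$. An edge is *thin* if the parts of its ends form a thin pair.

The *fragments* are the vertex sets of the components of the spanning subgraph of $G$ formed by the thin edges. The *quotient* $Q$ is the graph on the parts in which two different parts are adjacent when they form a thin pair. Its components are the *clusters*. The *type* of a part $A$ is the set $A^\perp$.

The following facts are direct consequences of the definitions.

**Property 5.**

*(i) The type of $A$ is the union of the parts that form a full pair with $A$.*

*(ii) Each fragment lies in the union of the parts of one cluster, and it meets every part of that cluster.*

*(iii) If $u$ lies in the part $A$ and in the fragment $K$, then $N[u]\setminus K=A^\perp\setminus K$.*

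*(iv) If $A$ and $B$ form a thin pair, then $1\le |N[w]\cap A|\le\varepsilon|A|$ for every $w\in B$. In particular, $|A|\ge1/\varepsilon$.*

The main result of this section says that a fragment interacts with the rest of $G$ in boundedly many ways.

**Theorem 3.** *There is a constant $\varepsilon>0$ such that, in every $\varepsilon$-sparse partition of a graph in $\mathcal C^{(r)}$, the parts of each cluster have at most $c$ different types.*

We need two lemmas. For every thin edge $uv$, fix a path $P_{uv}$ of length at most $r$ between $u$ and $v$ in $H$.

Let $B_0B_1\cdots B_L$ be a path in $Q$. Choose $u_0$ uniformly from $B_0$ and, for $i=1,\dots,L$, choose $u_i$ uniformly from $N[u_{i-1}]\cap B_i$. By equitability, each $u_i$ is uniform in $B_i$. We call the union of the paths $P_{u_{i-1}u_i}$ the *random lift* of $B_0\cdots B_L$. The next bound does not depend on $L$.

**Lemma 5.** *The random lift of an induced path of $Q$ with at least one edge contains any given vertex $p$ of $H$ with probability at most $\theta=\ell(r+1)\varepsilon$.*

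*Proof.* Fix $k\in\{0,\dots,r\}$. Let $E_i$ be the event that $p$ lies on $P_{u_{i-1}u_i}$, exactly $k$ steps after $u_{i-1}$. Call $i$ *active* if $E_i$ has positive probability. For active $i$, there are $x_i\in B_{i-1}$ and $y_i\in B_i$ with $d(x_i,p)\le k$ and $d(p,y_i)\le r-k$. The event $E_i$ implies $u_{i-1}\sim y_i$, so its probability is at most $\varepsilon$ by Property 5(iv).

If $i<j$ are active, then $x_i\sim y_j$. The parts $B_{i-1}$ and $B_j$ are different and nonadjacent in $Q$, so they form a full pair. For each active $i$, choose nonadjacent vertices $b_i\in B_{i-1}$ and $a_i\in B_i$. These vertices form a semi-ladder, so fewer than $\ell$ indices are active. Summing over $i$ and $k$ proves the lemma. ∎

**Lemma 6.** *Let $F$ be a graph with $j$ disjoint paths that link a $j$-element set $J$ to a $j$-element set $J'$, and let $B\subseteq V(F)$. There is a set $Y$ of $j$ vertices with the following property. If a path in $F-Y$ joins a vertex $s$ to $B$, then $s\notin J$, and for some $e\in B\setminus J'$ there are $j+1$ disjoint paths that link $J\cup\{s\}$ to $J'\cup\{e\}$.*

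*Proof.* Consider the matroid of Property 3 with target set $J'\cup B$. The closure of $J$ has rank $j$. Hence some set $Y$ of $j$ vertices meets all paths from this closure to $J'\cup B$. A vertex $s$ as in the statement is outside the closure. So $s\notin J$, and $J\cup\{s\}$ is linked to a subset $I$ of $J'\cup B$ with $j+1$ elements.

In the matroid with target set $J\cup\{s\}$, both $J'$ and $I$ are independent. The augmentation axiom gives the required $e\in I\setminus J'$. ∎

**Proof of Theorem 3.** Let $M$ be a large constant, to be fixed in Step 3 independently of $\varepsilon$. Put $\delta=(q^2+M)(r+1)\theta$, and choose $\varepsilon$ so small that $41q\delta<1$. Suppose that some cluster has at least $q$ types. We will contradict Lemma 4.

**Step 1: a tree of parts.** Choose an inclusion-minimal set of parts that is connected in $Q$ and has at least $q$ types. Let $T$ be a spanning tree of the subgraph of $Q$ induced by this set. Deleting a leaf loses at most one type, so exactly $q$ types occur in $T$. Choose parts $A_1,\dots,A_q$ of $T$ with these types, and call them *terminals*. By minimality, every leaf is a terminal.

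Choose $S\subseteq V$ with $|S|\le q^2$ that meets the symmetric difference of every two different sets among $\emptyset,A_1^\perp,\dots,A_q^\perp$. In particular, if a part of $T$ has nonempty type, then all its vertices are within distance $r$ of $S$. Call $a\in A_i$ *typical* if $N[a]\cap S=A_i^\perp\cap S$. All but a fraction $q^2\varepsilon$ of $A_i$ is typical. Typical vertices of different terminals have different sets $N[a]\cap S$.

A node of $T$ is *special* if it is a terminal or has degree at least three in $T$. It is *remote* if it is neither special nor adjacent in $T$ to a special node.

**Claim 1.** *If an edge of $Q$ joins a remote node to a node of $T$, then it is an edge of $T$.*

*Proof of the claim.* Let $BB'$ be a counterexample with $B$ remote. Let $B''$ be the neighbor of $B$ on the path from $B$ to $B'$ in $T$. Then $B''\ne B'$, and $B''$ is a non-terminal of degree two. Deleting $B''$ and adding $BB'$ leaves a tree that contains all terminals. This contradicts minimality. ∎

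The remote nodes induce disjoint paths in $T$. Those with at least one edge are the *long links*. Each remaining edge of $T$ is a *short link*. By Claim 1, every link is an induced path of $Q$, and no edge of $Q$ joins two different long links.

As $T$ has at most $q$ leaves, the degrees of its special nodes sum to at most $5q$. Hence there are at most $10q$ short links and at most $10q$ long links. The ends of the links are the *joints*. Every terminal is a joint. For a link $\lambda$, let $H_\lambda$ be the union of the paths $P_{uv}$ over all edges $uv$ of $G$ between consecutive parts of $\lambda$.

**Step 2: many copies of the tree.** Root $T$ at $A_1$. For a joint $B$, let $T_B$ be the subtree rooted at $B$, and let $\mu(B)\le41q$ be the total number of its joints and links. A *realization* of $T_B$ consists of:

- one vertex from each joint of $T_B$, which must be typical if the joint is a terminal;
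- for each link $\lambda$ of $T_B$, a path in $H_\lambda$ between the vertices chosen at the ends of $\lambda$, which must have length at most $r$ if $\lambda$ is short.

The vertex chosen from $B$ is the *root* of the realization. A family of realizations is *compatible* if their roots are distinct and, for each link $\lambda$, their paths for $\lambda$ are pairwise disjoint.

**Claim 2.** *Let $J$ be the set of roots of a compatible family of $j<M$ realizations of $T_B$. For all but a fraction $\mu(B)\delta$ of the vertices $s\in B$, the set $J\cup\{s\}$ is the set of roots of a compatible family of $j+1$ realizations.*

*Proof of the claim.* We use induction from the leaves. First exclude the vertices of $J$ and, if $B$ is a terminal, the vertices that are not typical. This removes a fraction at most $(M+q^2)\varepsilon\le\delta$ of $B$.

Let $\lambda$ be a link from $B$ down to a joint $B'$. The given family restricts to a compatible family for $T_{B'}$, with set of roots $J'$. By induction, all but a fraction $\mu(B')\delta$ of the vertices $e\in B'$ extend $J'$ as in the claim. Let $B^+$ be the set of these vertices.

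If $\lambda$ is short, let $Y$ be the set of vertices on the $j$ given paths for $\lambda$. If $\lambda$ is long, let $Y$ be given by Lemma 6, applied to $H_\lambda$, $J$, $J'$, and $B^+$. In both cases $|Y|\le M(r+1)$. By Lemma 5, the random lift of $\lambda$ avoids $Y$ and ends in $B^+$ with probability at least $1-\delta-\mu(B')\delta$. Its first vertex is uniform in $B$. Hence all but a fraction $(1+\mu(B'))\delta$ of the vertices $s\in B$ start a lift with these two properties.

For such an $s$, there are $j+1$ disjoint paths in $H_\lambda$ that link $J\cup\{s\}$ to $J'\cup\{e\}$, for some $e\in B^+$. If $\lambda$ is short, they are the given paths together with the lift, so they have length at most $r$. If $\lambda$ is long, they come from Lemma 6.

Over all links below $B$, we have excluded a fraction at most $\mu(B)\delta$. Let $s$ be any remaining vertex. Give each vertex of $J\cup\{s\}$ its path in every link directly below $B$, followed by the realization rooted at the other end of that path. The resulting family is compatible. ∎

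Starting from the empty family and applying Claim 2 repeatedly, we obtain $M$ compatible realizations of $T$. The paths of each realization form a connected subgraph of $H$. Call these subgraphs $W_1,\dots,W_M$. Each contains a typical vertex of every terminal, and each vertex of $H$ lies in at most $20q$ of them.

**Step 3: making the copies disjoint.** The paths of $W_j$ for short links have at most $10q(r+1)$ vertices in total. So they meet at most $200q^2(r+1)$ other subgraphs. Keep at least $M/(400q^2(r+1)+1)$ of the subgraphs, chosen so that no path for a short link in one of them meets another.

Let $Z$ be the set of vertices of $H$ within distance $2r$ of $S$. We show that every vertex $p$ shared by two of the kept subgraphs lies in $Z$. By compatibility and the choice just made, $p$ lies in $H_\lambda$ and in $H_{\lambda'}$ for two different long links $\lambda$ and $\lambda'$. Every vertex of a path $P_{uv}$ is within distance $r/2$ of one of its ends. So $p$ is within distance $r/2$ of a vertex $u$ in a part of $\lambda$, and of a vertex $u'$ in a part of $\lambda'$. Then $u\sim u'$. These two parts are different and nonadjacent in $Q$, so they form a full pair. The part of $u$ therefore has nonempty type. Hence $u$ is within distance $r$ of $S$, and $p\in Z$.

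It follows that the components of the graphs $W_j-Z$, over all kept $j$, are pairwise disjoint. Contract each of them to one vertex, and delete all other vertices outside $Z$. Let $H^*\in\mathcal C$ be the resulting minor.

Since $q\ge2$, some terminal has nonempty type, so every $W_j$ meets $Z$. Thus every vertex of $H^*$ is within distance $2r+1$ of $S$ in $H^*$. Each component of $H^*$ has diameter at most $q^2(4r+3)$. By Property 1, $H^*$ has a tree-decomposition of width at most the constant $\tau=f(q^2(4r+3))$.

For each kept $j$, the bags that meet the image of $W_j$ form a subtree of the decomposition. Every bag belongs to at most $20q(\tau+1)$ of these subtrees. Intersection graphs of subtrees of a tree are perfect, and pairwise intersecting subtrees have a common node. So a fraction at least $1/(20q(\tau+1))$ of the subtrees are pairwise disjoint, and the corresponding subgraphs $W_j$ are pairwise disjoint in $H$. The choice
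$$M=M_0\cdot(400q^2(r+1)+1)\cdot20q(\tau+1)$$
now contradicts Lemma 4. ∎

From now on, $\varepsilon$ is the constant of Theorem 3 and $t$ is the corresponding constant of Lemma 3. The *sides* of a set $X\subseteq V$ are the maximal subsets of $X$ whose vertices have the same neighbors outside $X$. The next lemma counts fragments over all sparse partitions at once.

**Lemma 7.** *At most $n(n+1)^{\ell c}$ subsets of $V$ occur as a fragment of some $\varepsilon$-sparse partition of $G$. Each of them has at most $c$ sides.*

*Proof.* Let $K$ be a fragment, and let $U_1,\dots,U_c$ list the types in its cluster, with repetitions if necessary. The bound on the sides follows from Property 5(iii).

Delete from $G$ all edges between $U_i$ and $U_i^\perp$, for every $i$. By equitability, both sets are unions of parts, and every pair of parts with one in each set is full. So no thin edge is deleted.

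Now let $uw$ be an edge with $u\in K$ and $w\notin K$, and let $U_i$ be the type of the part of $u$. Then $u\in U_i^\perp$, and $w\in U_i$ by Property 5(iii). So $uw$ is deleted.

Hence $K$ is a component of the remaining graph. It is determined by one of its vertices and by $c$ closed sets, and Lemma 2 gives the bound. ∎

## 5 Algorithmic Framework

The input consists of two vertex-colored graphs in $\mathcal C^{(r)}$ with $n$ vertices each. We use dynamic programming over their fragments.

**Definition 2.** A *piece* is a tuple $\mathcal X=(X;X_1,\dots,X_a)$. Here $X$ is the vertex set of an input graph, or a fragment of an $\varepsilon$-sparse partition of an input graph, and $X_1,\dots,X_a$ are the sides of $X$ in some order. An *isomorphism* from $\mathcal X$ to $\mathcal X'=(X';X_1',\dots,X_a')$ is a color-preserving isomorphism between the subgraphs induced by $X$ and $X'$ that maps each $X_i$ onto $X_i'$.

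By Lemma 7 there are polynomially many pieces. We describe a recursive procedure that compares two pieces. Its answers, with an isomorphism for each positive answer, are stored in a table. Pieces are generated only when the recursion reaches them.

Let $\mathcal X$ lie in $G$ and $\mathcal X'$ in $G'$, where $G$ and $G'$ may be the same input graph. We reject if the pieces differ in size or in their number of sides. If both have one vertex, we compare colors. Otherwise we fix $v\in X$ and run one *trial* for each $v'\in X'$. We accept if some trial succeeds.

A trial maintains partitions $\pi$ of $X$ and $\pi'$ of $X'$, and a set $\Lambda$ of bijections from $\pi$ to $\pi'$. It has the following invariant.

> **(I)** $\Lambda$ is a $t$-bounded coset. Every isomorphism from $\mathcal X$ to $\mathcal X'$ that maps $v$ to $v'$ also maps $\pi$ to $\pi'$ and induces an element of $\Lambda$.

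Initially, $\pi$ consists of $\{v\}$ and the nonempty sets $X_i\setminus\{v\}$, and $\pi'$ is defined in the same way. The set $\Lambda$ consists of the one bijection that matches corresponding sets.

The trial fails if this bijection does not exist, if $\Lambda$ ever becomes empty, or if $\pi$ and $\pi'$ call for different operations below. In each of these cases, no isomorphism maps $v$ to $v'$. We describe the operations for $\mathcal X$. They are applied to $\mathcal X'$ as well.

**Refinement operation.** Suppose that $\pi$ is not equitable in $G[X]$. Give each vertex $u$ of a part $A$ the code
$$\{(A,*)\}\cup\{(B,|N[u]\cap B|):B\in\pi\},$$
which is a subset of $\pi\times\{*,0,\dots,n\}$. The new parts are the maximal sets of vertices with equal codes.

Let $\Lambda$ act on first coordinates. By Property 4, we can restrict it to the bijections that map the set of codes for $\mathcal X$ onto the set of codes for $\mathcal X'$. We then replace $\Lambda$ by the induced bijections between codes, that is, between the new parts.

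**Splitting operation.** Suppose that $\pi$ is equitable but not $\varepsilon$-sparse in $G[X]$. Since $G[X]\in\mathcal C^{(r)}$, we can apply Lemma 3 in $G[X]$ to every part that violates Definition 1.

Restrict $\Lambda$ to the bijections that preserve the number of subsets into which each part is split. Then replace it by the set of all bijections between the new partitions that induce a member of $\Lambda$ on the old ones. The new group is an extension of a product of symmetric groups of degree at most $t$ by a $t$-bounded group, so it is $t$-bounded.

Both operations are isomorphism-invariant, and so they preserve (I). Each strictly refines $\pi$. After at most $n$ operations, $\pi$ and $\pi'$ are $\varepsilon$-sparse.

**Assembly operation.** Add each vertex outside $X$ to $\pi$ as a singleton part. Because $\pi$ refines the sides of $X$, this gives an $\varepsilon$-sparse partition of $G$, and the added parts belong to no thin pair. We take types and sides in $G$, but we consider only the fragments and clusters inside $X$. Each such fragment is smaller than $X$, since $\{v\}$ is one of them.

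Let $K$ be a fragment, and let $A$ and $B$ be parts of its cluster. By Property 5(iii), the set $A\cap K$ lies in a single side of $K$. Moreover, $A\cap K$ and $B\cap K$ lie in the same side if and only if
$$A^\perp\setminus K=B^\perp\setminus K. \tag{1}$$

This condition is the same for all fragments of the cluster. Indeed, if there are at least two, then $K$ contains no part, by Property 5(ii). As types are unions of parts, (1) then says that $A^\perp=B^\perp$.

Group the parts of each cluster according to (1), and call the union of each group a *cell*. A cluster has at most $c$ cells $D_1,\dots,D_a$. For each of its fragments $K$, the tuple $(K;K\cap D_1,\dots,K\cap D_a)$ is a piece. We attach three kinds of labels.

- **(L1)** Each cell is labeled by the index $i$ of the side $X_i$ that contains it.
- **(L2)** Each ordered pair of cells, possibly equal, is labeled by whether some edge between them joins two different fragments.
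- **(L3)** Each tuple $(D_1,\dots,D_a)$ that lists the cells of one cluster is labeled by the multiset of isomorphism classes of the pieces $(K;K\cap D_1,\dots,K\cap D_a)$, where $K$ ranges over the fragments of the cluster.

The labels (L3) are computed by recursively comparing the smaller pieces that arise from $\mathcal X$ and $\mathcal X'$.

Using Property 4, we restrict $\Lambda$ to the bijections that map cells to cells, and we pass to the induced bijections between cells. We then restrict to those that preserve all labels. The trial succeeds if a bijection remains.

The next lemma shows that (L2) describes all edges between different fragments.

**Lemma 8.** *Let $u$ and $w$ be vertices of $X$ in different fragments. Whether $u\sim w$ depends only on the cells of $u$ and $w$.*

*Proof.* Suppose that $u\sim w$. Let $u$ lie in the part $A$ and the fragment $K$, and let $w$ lie in the part $B$ and the fragment $K'$. Let $A_1$ and $B_1$ be any parts in the cells of $u$ and $w$, respectively. It suffices to show that $A_1$ and $B_1$ form a full pair.

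By Property 5(iii) and (1), we have $w\in A^\perp\setminus K=A_1^\perp\setminus K$. So $A_1$ and $B$ form a full pair. By Property 5(ii), $A_1$ has a vertex in $K$. This vertex lies in $B^\perp\setminus K'=B_1^\perp\setminus K'$. So $A_1$ and $B_1$ form a full pair. ∎

**Lemma 9.** *If the recursive answers are correct, then some trial succeeds if and only if $\mathcal X$ and $\mathcal X'$ are isomorphic. A successful trial yields an isomorphism in polynomial time.*

*Proof.* Let $\varphi$ be an isomorphism, and consider the trial with $v'=\varphi(v)$. By (I), $\varphi$ maps the final partition $\pi$ to $\pi'$ and induces an element of $\Lambda$. It therefore maps fragments to fragments and clusters to clusters.

Two vertices of a fragment $K$ lie in the same side of $K$ if and only if they lie in the same $X_i$ and have the same neighbors in $X\setminus K$. So $\varphi$ also preserves the sides of fragments. Consequently it preserves the cells and their labels, and the trial succeeds.

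Conversely, let $\lambda$ be a label-preserving bijection between the cells. For each cluster, order its cells as $D_1,\dots,D_a$. By (L3), the cells $\lambda(D_1),\dots,\lambda(D_a)$ are those of one cluster of $\mathcal X'$. The fragments of the two clusters can be matched so that matched fragments $K$ and $K'$ have a color-preserving isomorphism that maps each $K\cap D_j$ onto $K'\cap\lambda(D_j)$. These isomorphisms are in the table.

Their union, over all clusters, is a color-preserving bijection from $X$ to $X'$. It preserves adjacency inside fragments by construction, and between fragments by (L2) and Lemma 8. By (L1), it maps each $X_i$ onto $X_i'$. ∎

**Proof of Theorem 2(a).** Compare the pieces $(V;V)$ and $(V';V')$ given by the vertex sets of the two input graphs. Recursive calls involve strictly smaller pieces, so correctness follows from Lemma 9 by induction.

By Lemma 7, the table has polynomially many entries. Each entry needs at most $n$ trials, and each trial performs at most $n+1$ operations. Apart from recursive calls, every operation takes polynomial time, by Lemma 3 and Property 4. ∎

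**Proof of Theorem 1.** Let the surface have Euler genus $g$, and let $\mathcal C$ be the minor-closed class of graphs of Euler genus at most $g$. By Euler's formula, $\mathcal C$ excludes $K_{3,2g+3}$, which is an apex graph. Every map graph on the surface has the form $W^2[V]$ with $W\in\mathcal C$ [4, 6]. It therefore belongs to $\mathcal C^{(2)}$, and Theorem 2(a) applies. ∎

## 6 Conclusions and Open Problems

Isomorphism of map graphs can be tested in polynomial time without finding a map, and the same holds for fixed powers of apex-minor-free graphs. The most immediate problem is to obtain a small exponent for map graphs on the sphere. For other surfaces, one may ask whether the problem is fixed-parameter tractable in the genus.

Planar graphs have bounded Weisfeiler–Leman dimension [15]. Does the same hold for map graphs? Our splitting operation relies on group computations, so the proof does not answer this.

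Finally, Theorem 2 classifies all minor-closed classes when $r\ge4$. For $r\in\{2,3\}$ we have proved only the positive part, and the exact boundary remains to be found.

## Appendix: Hardness for Powers of Apex Graphs

**Proof of Theorem 2(b).** Adding three universal vertices to both input graphs preserves isomorphism and non-isomorphism. So it suffices to encode graphs $F$ of minimum degree at least three.

*The construction.* Let $F$ have $m$ edges. Subdivide every edge into a path whose vertices, including its two ends, carry the labels
$$\gamma\,(\alpha\gamma\beta\beta\gamma)^m\,\alpha\gamma .$$
This word is a palindrome, so the resulting labeled graph $F^*$ does not depend on any choice of directions. Form the unlabeled graph $G_F$ from $F^*$ by adding all $\alpha\alpha$-edges and all $\alpha\beta$-edges. None of these is an edge of $F^*$.

In $G_F$, the $\alpha$-vertices have larger degree than the $\beta$-vertices, which have larger degree than the $\gamma$-vertices. So $G_F$ determines the labels and hence $F^*$. Suppressing the vertices of degree two recovers $F$. Thus $F\cong F'$ if and only if $G_F\cong G_{F'}$. It remains to find an apex graph $H$ with $G_F=H^r[V(F^*)]$.

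*The witness.* Take a straight-line drawing of $F$ in general position. Each edge has fewer than $m$ crossings. We can therefore place the subdivision vertices so that every edge of $F^*$ has at most one crossing, and every crossing involves one $\alpha\gamma$-edge and one $\beta\beta$-edge.

Replace every edge of $F^*$ by a path of length $r$, turning each crossing into a common vertex of the two paths. Put this vertex one step from the $\alpha$-end, and $\lfloor r/2\rfloor$ and $\lceil r/2\rceil$ steps from the two $\beta$-ends.

Finally, add a vertex $z$ that is adjacent to all $\alpha$-vertices and is joined to each $\beta$-vertex by a new path of length $r-1$. Call the result $H$. The graph $H-z$ is planar.

*The distances.* Consider the paths of $H$ whose ends are in $V(F^*)$ and whose inner vertices are not. Those that replace edges of $F^*$ have length $r$. The others are listed below; the inequalities use $r\ge4$.

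| Route | Ends | Length |
|---|---|---|
| turning at a crossing | $\alpha,\beta$ | at least $1+\lfloor r/2\rfloor>r/2$ |
| turning at a crossing | $\gamma,\beta$ | at least $r-1+\lfloor r/2\rfloor>r$ |
| through $z$ | $\alpha,\alpha$ | $2$ |
| through $z$ | $\alpha,\beta$ | $r$ |
| through $z$ | $\beta,\beta$ | $2r-2>r$ |

Every path of $H$ between vertices of $F^*$ is a concatenation of such paths. So the only other vertices of $F^*$ within distance $r$ of a $\gamma$-vertex are its neighbors in $F^*$.

Each of the paths above that has a $\beta$-end is longer than $r/2$. Hence two $\beta$-vertices are within distance $r$ only if they are adjacent in $F^*$.

All $\alpha\alpha$-pairs and all $\alpha\beta$-pairs are within distance $r$ through $z$. Therefore $H^r[V(F^*)]=G_F$. ∎
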